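\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
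\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ram}{Ram}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Rational towers and Abhyankar's lemma]{Fundamental groups of rational towers and Abhyankar's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a strictly local normal singularity of characteristic zero. We prove that a Galois tower of finite covers of $X$, all \'etale over a fixed dense open subset, has a virtually abelian Galois group as soon as its members have rational singularities. If all quasi-\'etale covers of $X$ have rational singularities, then the \'etale fundamental group of its regular locus is finite. We also obtain a form of Abhyankar's lemma with no condition on the canonical class or on the number of boundary components. As applications, we prove finiteness of the local fundamental group for splinters of any dimension whose characteristic is large in terms of their equations, and finiteness of the fundamental group of the regular locus for projective splinters over a discrete valuation ring of mixed characteristic. The proofs use neither the minimal model program nor the $F$-signature.
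\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CS}, Carvajal-Rojas and St\"abler described the covers of a singularity $X$ that are tamely ramified along a prime divisor $P$, when $(X,P)$ is purely log terminal or purely $F$-regular. Up to a finite group, these covers are cyclic. Their result builds on the finiteness of local fundamental groups of KLT singularities \cite{Xu} and of strongly $F$-regular ones \cite{CST}. Over $\C$, finiteness was later extended to the topological fundamental group of the regular locus \cite{Braun}, and a Jordan property was proved in \cite{BFMS}. All these theorems depend on positivity of the anticanonical class, which enters through Fano varieties or through the $F$-signature. In this paper we show that, for \'etale fundamental groups, a cohomological consequence of that positivity is enough. We work in the following setup.

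\begin{setup}\label{setup.main}
Let $(R,\m,k)$ be an excellent strictly local normal domain of dimension $d\geq 2$. Set $X\coloneqq\Spec R$ and let $U\subset X_\reg$ be a dense open subset. A \emph{tower} over $U$ is a quotient $\Gamma$ of $\pi_1(U)$ by a closed normal subgroup. For an open normal subgroup $N\subset\Gamma$, let $U_N\to U$ be the corresponding Galois cover and let $X_N=\Spec R_N$ be the normalization of $X$ in $U_N$.
\end{setup}

\begin{terminology}[Rational towers]
The tower $\Gamma$ is \emph{quasi-\'etale} if every $X_N\to X$ is \'etale in codimension $1$. When $R$ contains $\Q$, the tower is \emph{rational} if every $X_N$ has rational singularities.
\end{terminology}

Our main theorem describes rational towers.

\begin{theoremA}[Theorem~\ref{thm.local}]
Work in Setup~\ref{setup.main} with $\Q\subset R$, and let $\Gamma$ be a rational tower.
\begin{enumerate}[(a)]
\item $\Gamma$ has an open normal abelian subgroup generated by $d$ elements.
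\item If $\Gamma$ is quasi-\'etale, then it is finite.
\end{enumerate}
In particular, if all quasi-\'etale covers of $X$ have rational singularities, then $\pi_1(X_\reg)$ is finite.
\end{theoremA}

Quasi-\'etale covers of a KLT singularity are KLT and hence rational. Thus Theorem~A contains Xu's theorem, and proves it without the minimal model program. Its hypothesis is strictly weaker than being of KLT type, whereas rationality of $X$ alone is not sufficient; see \S\ref{sec.examples}.

The weaker hypothesis is what allows us to treat \emph{splinters}, the rings that are direct summands of all their finite extensions. In characteristic $p$, a $\Q$-Gorenstein splinter is $F$-regular \cite{Singh}, so \cite{CST} applies to it. For a general splinter one has neither a positive $F$-signature nor a KLT boundary to work with. However, its quasi-\'etale covers are again splinters, and so they are $F$-rational. Below, $\pi_1^{\mathrm t,D}(X_\reg)$ classifies the covers that are \'etale over $X_\reg\smallsetminus D$ and tamely ramified along $D$ in the sense of \cite{GM}.

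\begin{theoremB}[Theorem~\ref{thm.liftable}, Proposition~\ref{prop.largep}]
For every integer $\nu$ there is an integer $p_0(\nu)$ with the following property. Let $k$ be an algebraically closed field of characteristic $p>p_0(\nu)$. Consider a normal subvariety of $\mathbb{A}^\nu_k$ of dimension $d\geq2$ and a reduced divisor on it, both defined by equations of degree at most $\nu$. Let $(X=\Spec R,D)$ be the henselization of this pair at a closed point, and suppose that $R$ is a splinter.
\begin{enumerate}[(a)]
\item The group $\pi_1(X_\reg)$ is finite, of order prime to $p$.
\item If $(X,D)$ is $F$-pure, then $\pi_1^{\mathrm t,D}(X_\reg)$ has an open normal abelian subgroup generated by $d$ elements.
\end{enumerate}
Both statements hold for every $p$ if $(X,D)$ has a log resolution that lifts to the Witt vectors in the sense of Definition~\ref{def.liftable}.
\end{theoremB}

For projective schemes of mixed characteristic, no restriction on $p$ is needed.

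\begin{theoremC}[Theorem~\ref{thm.mixed}]
Let $V$ be a complete discrete valuation ring of mixed characteristic with algebraically closed residue field. If an integral, flat, projective $V$-scheme $\sX$ is a splinter, then $\pi_1(\sX_\reg)$ is finite.
\end{theoremC}

\begin{remark}
The conclusion of Theorem~C was obtained in \cite[Theorem 7.4]{CLMST}, over more general bases, for log Fano pairs that stay globally $+$-regular under small perturbations. The same hypotheses appear in \cite[Theorem C]{Vial}. Unlike arguments with signatures, ours give no explicit bound on the orders of the groups. We also do not settle whether Theorem~B holds for all $p$ without a lifting; see Question~\ref{que.allp}.
\end{remark}

A smooth projective variety whose \'etale covers all satisfy $\chi(\sO)=1$ is simply connected, because $\chi(\sO)$ is multiplicative. This argument goes back to \cite{Serre} and was applied to proper splinters in \cite{KV}. It does not apply to Theorem~A, since the covers ramify along the exceptional divisors of a log resolution $Y\to X$. We deduce Theorem~A formally from two other properties, which concern the inertia subgroups of $\Gamma$ at the points of $Y$.
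\begin{itemize}
\item They are abelian, and they form finitely many conjugacy classes.
\item Every finite abelian subquotient of $\Gamma$ that is cyclic away from a prime $\ell$ is covered by one of them, up to an index bounded in terms of $d$ and $\ell$. The index is $1$ if $\ell>d+1$.
\end{itemize}
The first property is the classical Abhyankar lemma. The second one follows from rationality, through a fixed point theorem that we prove with the Frobenius map (Proposition~\ref{prop.fixed}). In Theorem~\ref{thm.formal} we show that, in any profinite group, these two properties force one of the subgroups to be open. The argument applies to global towers as well. For instance, a smooth complex variety whose \'etale fundamental group is not virtually abelian has a finite \'etale cover whose smooth projective models carry a nonzero holomorphic form of positive degree (Corollary~\ref{cor.forms}).

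\subsection{Abhyankar's lemma}
Suppose that $X$ is regular and $D=\{t_1\cdots t_r=0\}$ has normal crossings. Abhyankar's lemma says that every tame cover branched along $D$ is dominated by one obtained by extracting roots of the $t_i$. The authors of \cite{CS} ask for which singularities a statement of this kind survives, and they leave open the case of divisors with several components. In characteristic zero, we find that the only obstruction, up to a finite cover, is the existence of a cover with irrational singularities.

\begin{theoremD}[Corollary~\ref{cor.kummer}]
Work in Setup~\ref{setup.main} with $\Q\subset R$. Suppose that every cover of $X$ that is \'etale over $U$ has rational singularities. Then there are a Galois \'etale cover $U'\to U$ and units $f_1,\ldots,f_r$ on $U'$, with $r\leq d$, such that $\pi_1(U')\cong\hat\Z^r$ and every connected finite \'etale cover of $U$ is dominated by $U'\bigl[f_1^{1/e},\ldots,f_r^{1/e}\bigr]$ for some $e$.
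\end{theoremD}

\begin{convention}
All schemes are noetherian and excellent. Covers are finite, surjective, and normal. Fundamental groups are \'etale, and base points are omitted. Generation of profinite groups is meant topologically. An open subset is \emph{big} if its complement has codimension at least $2$. We abbreviate ``simple normal crossings'' to SNC.
\end{convention}

\section{Preliminaries on rational singularities and splinters}

We collect the two consequences of rationality that we need, and then check that tame covers preserve splinters.

\subsection{Acyclic schemes}\label{sec.acyclic}
Let $S$ be the spectrum of an excellent strictly local $\Q$-algebra with residue field $k$. The case $S=\Spec k$ is allowed.

\begin{definition}
An integral projective $S$-scheme $Z$ is \emph{acyclic} if $H^i(W,\sO_W)=0$ for all $i>0$, where $W\to Z$ is a projective resolution of singularities.
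\end{definition}

This does not depend on $W$ \cite[Theorem 1.1]{CR}. If $Z$ is normal and finite over $S$, it says that $Z$ has rational singularities. By functorial resolution \cite{Tem12,Tem18}, we may choose $W$ so that its reduced closed fiber is either $W$ itself or an SNC divisor, and so that a given action of a finite group on $Z/S$ lifts to $W$. We call such a $W$ a \emph{good resolution}.

The next lemma is well known; its first part is Steenbrink's argument \cite{Ste}.

\begin{lemma}\label{lem.fiber}
Let $W$ be a good resolution of an acyclic $S$-scheme, with reduced closed fiber $E$. Then $H^0(E,\sO_E)=k$ and $H^i(E,\sO_E)=0$ for $i>0$. Moreover, $\Pic W$ is finitely generated.
\end{lemma}

\begin{proof}
Since $S$ is henselian, $E$ is connected, and so $H^0(E,\sO_E)=k$. Let $J$ be the ideal of $E$ and let $E_n$ be the subscheme defined by $J^n$. A coefficient field for the completion of $S$ makes each $E_n$ a projective $k$-scheme. The map $H^i(E_n,\sO_{E_n})\to H^i(E,\sO_E)$ is surjective. To see this, we may assume $k=\C$ by the Lefschetz principle. Then $H^i(E,\C)\to H^i(E,\sO_E)$ is surjective by Hodge theory for SNC varieties, and it factors through $H^i(E_n,\sO_{E_n})$. All these spaces have finite dimension, so $\varprojlim H^i(E_n,\sO_{E_n})$ surjects onto $H^i(E,\sO_E)$. For $i>0$, this limit is zero by the theorem on formal functions.

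As $H^1(E,\sO_E)=0$, the group $\Pic E$ is finitely generated by the theorem of the base \cite[XIII, 5.1]{SGA6}. It remains to show that $\Pic W\to\Pic E$ is injective. We have $H^1(W,J)=0$, because $H^0(W,\sO_W)\to H^0(E,\sO_E)$ is surjective. The logarithm identifies the kernel of $\Pic E_n\to\Pic E$ with $H^1(W,J/J^n)$, and the inverse limit of these groups is the completion of $H^1(W,J)=0$. Hence a line bundle that is trivial on $E$ is trivial on every $E_n$. By formal functions, its trivializing section on $E$ then lifts to $W$. The lift vanishes nowhere, since $W$ is proper over $S$.
\end{proof}

\begin{lemma}\label{lem.abelian}
Let $Z$ be a normal acyclic $S$-scheme and $U'\subset Z_\reg$ a dense open subset. Let $f_1,\ldots,f_r$ represent a basis of the free abelian group $\sO(U')^\times/\sO(Z)^\times$. Their Kummer characters define a surjection $\pi_1(U')^{\mathrm{ab}}\to\hat\Z(1)^r$ with finite kernel. In particular, $\pi_1(U')^{\mathrm{ab}}$ is finite if $U'$ is big.
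\end{lemma}

\begin{proof}
The quotient $\sO(U')^\times/\sO(Z)^\times$ embeds in the group of divisors supported on $Z\smallsetminus U'$. So it is free of finite rank, and it is zero if $U'$ is big. The ring $\sO(Z)$ is a strictly local $\Q$-algebra, so $\sO(Z)^\times$ is divisible. The Kummer sequence therefore gives
\[
0\to(\Q/\Z)^r\to H^1\bigl(U',\Q/\Z(1)\bigr)\to(\Pic U')_{\mathrm{tors}}\to0.
\]
For a good resolution $W$, there are surjections $\Pic W\to\Cl Z\to\Pic U'$. Thus the last term is finite by Lemma~\ref{lem.fiber}. Now take Pontryagin duals.
\end{proof}

\subsection{Splinters}\label{sec.splinters}
A scheme $Z$ is a \emph{splinter} if $\sO_Z\to\pi_*\sO_{Z'}$ splits for every finite surjective $\pi\colon Z'\to Z$. We use the following facts.
\begin{enumerate}[(S1)]
\item An excellent local splinter of characteristic $p$ is $F$-rational, and hence Cohen--Macaulay and pseudo-rational \cite{Smi94,Smi97}.
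\item If $\sR$ is an excellent local domain of mixed characteristic and $\sR/p\sR$ is $F$-rational, then $\sR$ is pseudo-rational \cite[\S3]{MS}.
\item A splinter $\sX$ that is projective over a complete discrete valuation ring of residue characteristic $p$ is pseudo-rational and satisfies $H^i(\sX,\sO_\sX)=0$ for $i>0$ \cite[\S6]{BMP}.
\end{enumerate}
The rings to which we apply these facts have dualizing complexes, so pseudo-rationality passes to their localizations. In characteristic zero, and in dimension two, it is equivalent to rationality \cite{LT}.

Let $R$ be an $F$-finite normal local domain and $D$ a reduced divisor on $X=\Spec R$. The pair $(X,D)$ is \emph{$F$-pure} if $R\to F^e_*R\bigl((p^e-1)D\bigr)$ splits for some $e>0$, and hence for all multiples of $e$. If $R$ is a splinter, then $(X,0)$ is $F$-pure. The following lemma is a variant of the trace arguments in \cite{CST,CS,KV}.

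\begin{lemma}\label{lem.splinter}
Let $R$ be an $F$-finite strictly local splinter with algebraically closed residue field, and suppose that $(X,D)$ is $F$-pure. Let $\Spec R'\to X$ be a connected cover of degree $n$ that is \'etale over $X_\reg\smallsetminus D$ and tamely ramified along $D$. Then $R'$ is a splinter and $p\nmid n$.
\end{lemma}

\begin{proof}
It suffices to split finite extensions $R'\subset T$ in which $T$ is a normal domain. Let $\pi\colon\Spec T\to X$ be the induced map, and let $P$ be the pullback to $T$ of the ramification divisor $\Ram$ of $R'/R$. Tameness gives $P\leq(1-1/n)\pi^*D$. Choose $q=p^e\geq n$ together with a splitting $\varphi\colon F^e_*R((q-1)D)\to R$, and choose an $R$-linear splitting $s\colon T\to R$. We have $qP\leq(q-1)\pi^*D$. Localizing at height-$1$ primes shows that $s$ extends to a map $T((q-1)\pi^*D)\to R((q-1)D)$. Hence
\[
\psi\colon T(P)\to R,\qquad t\mapsto\varphi\bigl(F^e_*s(t^q)\bigr),
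\]
is well defined. It is $R$-linear, and $\psi(1)=1$.

The trace pairing identifies $R'$ with the $R$-dual of $R'(\Ram)$. So, for $t\in T$, there is a unique $\theta(t)\in R'$ with $\psi(at)=\Tr(a\theta(t))$ for all $a\in R'(\Ram)$. The map $\theta\colon T\to R'$ is $R'$-linear and $\Tr\theta(1)=1$. The trace sends the maximal ideal of $R'$ into $\m$ \cite[Lemma 2.10]{CST}. Thus $\theta(1)$ is a unit and $R'\subset T$ splits. Finally, $\theta(1)$ has the same residue as some $u\in R$, and then $1\equiv nu\bmod\m$.
\end{proof}

\section{Digression on inertia groups}

This section has two parts. We first establish the geometric facts behind the two properties listed in the introduction. We then prove the theorem on profinite groups that turns them into Theorem~A.

\subsection{Inertia along a normal crossings divisor}\label{sec.inertia}
Let $Y$ be a regular integral scheme and $B$ an SNC divisor on it. Let $G$ be a finite group whose order $e$ is invertible on $Y$, and let $Y_G$ be the normalization of $Y$ in a $G$-torsor over $Y\smallsetminus B$. Let $t_1,\ldots,t_r$ be local equations for the components of $B$ through a geometric point $y$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, there are an \'etale neighborhood $Y'$ of $y$ and a homomorphism $\mu_e^r\to G$ such that
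\begin{equation}\label{eq.local}
Y_G\times_YY'\cong\Bigl(G\times Y'\bigl[t_1^{1/e},\ldots,t_r^{1/e}\bigr]\Bigr)\big/\mu_e^r.
\end{equation}

Suppose now that $Y$ is a $\Q$-scheme and that $\Gamma$ is a quotient of $\pi_1(Y\smallsetminus B)$. For an open normal subgroup $N\subset\Gamma$, write $Y_N$ for the corresponding cover of $Y$. The \emph{inertia groups at $y$} are the conjugates of the image of $\pi_1(\Spec\sO^{\mathrm{sh}}_{Y,y}\smallsetminus B)$ in $\Gamma$. Their images in $\Gamma/N$ are the stabilizers of the geometric points of $Y_N$ over $y$.

\begin{lemma}\label{lem.inertia}
The inertia groups are abelian and generated by $\dim Y$ elements. As $y$ varies, they form finitely many conjugacy classes.
\end{lemma}

\begin{proof}
By Abhyankar's lemma they are quotients of $\hat\Z^r$ with $r\leq\dim Y$. Partition $Y$ according to the set of components of $B$ through a point, and take connected components. This gives finitely many strata. In \eqref{eq.local}, the stabilizers over every point of $\{t_1=\cdots=t_r=0\}$ are the conjugates of the image of $\mu_e^r$. So their conjugacy class is locally constant, and hence constant, along each stratum. Inertia groups at two points of one stratum thus have conjugate images in every $\Gamma/N$. By compactness they are conjugate in $\Gamma$.
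\end{proof}

\subsection{Fixed points via Frobenius}
For $\ell$-groups, fixed point theorems of the following kind are due to Haution \cite{Hau} and, with sharp bounds in the smooth case, to Koll\'ar--Zhuang \cite{KZ}; see also \cite{JXu}. We need to allow singular schemes and a cyclic factor of order prime to $\ell$. Our proof rests on the standard fact that Frobenius acts as $p^j$ on the $j$-dimensional part of the Grothendieck group.

For each prime $\ell$, fix an integer $b_\ell>1$ whose class generates $(\Z/\ell)^\times$, and set
\[
c(n,\ell)\coloneqq v_\ell\Bigl(\prod_{j=1}^n\bigl(b_\ell^j-1\bigr)\Bigr).
\]
Note that $c(n,\ell)=0$ if $\ell>n+1$.

\begin{proposition}\label{prop.fixed}
Let $E$ be a projective scheme of dimension at most $n$ over an algebraically closed field $k$ of characteristic zero. Suppose that $H^0(E,\sO_E)=k$ and $H^i(E,\sO_E)=0$ for $i>0$. Let $A$ be a finite abelian group acting on $E$, whose prime-to-$\ell$ part is cyclic. Then some subgroup of $A$ of index dividing $\ell^{c(n,\ell)}$ has a fixed point.
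\end{proposition}

\begin{proof}
Set $c=c(n,\ell)$. Let $g$ generate the prime-to-$\ell$ part of $A$, and let $m$ be its order. Spread out $E$ and the action over a finitely generated subring of $k$. After inverting an element of this subring, we may assume that $|A|$ is invertible and that all geometric fibers satisfy our hypotheses on dimension and cohomology. We may also assume that a subgroup without fixed points on $E$ has none on any fiber. All large primes occur as residue characteristics. By Dirichlet's theorem, we may therefore replace $k$ by $\overline{\mathbb F}_p$, where
\[
p\equiv1\bmod m\qquad\text{and}\qquad p\equiv b_\ell\bmod\ell^{c+1}.
\]
The integer $\tau\coloneqq\prod_{j=1}^n(p^j-1)$ then has $\ell$-adic valuation $c$.

For an $A$-equivariant coherent sheaf $\sF$ on $E$, let $\lambda(\sF)\in\Z[\zeta_m]$ be the value at $g$ of the Brauer character of $\sum(-1)^iH^i(E,\sF)$. The function $\lambda$ is additive in exact sequences, and $\lambda(\sO_E)=1$. The absolute Frobenius $F$ commutes with $A$. The eigenvalues of $g$ on $H^i(E,F_*\sF)$ are the $p$-th roots of its eigenvalues on $H^i(E,\sF)$. Since $p\equiv1\bmod m$, we get
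\begin{equation}\label{eq.frob}
\lambda(F_*\sF)=\lambda(\sF).
\end{equation}
Let $\fa_j\subset\Z[\zeta_m]$ be the ideal generated by the $\lambda(\sF)$ with $\dim\operatorname{Supp}\sF\leq j$, and set $\fa_{-1}=0$. By a \emph{$j$-orbit} we mean the reduced union of the translates of a $j$-dimensional subvariety of $E$.

\begin{claim}\label{cla.devissage}
Modulo $\fa_{j-1}$, the ideal $\fa_j$ is generated by the elements $\lambda(\sO_Z)$, where $Z$ runs over the $j$-orbits. Moreover, $(p^j-1)\fa_j\subset\fa_{j-1}$.
\end{claim}

\begin{proof}[Proof of claim]
Filter a sheaf by the powers of the ideal of its reduced support, and restrict the quotients to the orbits of the components. This shows that $\fa_j$ is generated, modulo $\fa_{j-1}$, by the values of $\lambda$ on equivariant $\sO_Z$-modules $\sF$, where $Z$ is a $j$-orbit. The class of $\lambda(\sF)$ modulo $\fa_{j-1}$ depends only on the restriction of $\sF$ to the generic points of $Z$, with its action. Indeed, two sheaves with the same restriction map to it, and each differs from the sum of the two images by sheaves with smaller support.

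Let $\kappa$ be the function field of a component of $Z$. Let $A_1$ be the stabilizer of that component, and let $A_0\subset A_1$ be the kernel of the action on $\kappa$. The generic stalk of $\sF$ is a $\kappa$-vector space with a semilinear action of $A_1$. It decomposes into eigenspaces for $A_0$, and these are stable under $A_1$ because $A$ is abelian. Every character of $A_0$ extends to a character $\chi\colon A\to k^\times$. By Galois descent for $A_1/A_0$, the corresponding eigenspace is a sum of copies of $\kappa\otimes\chi$. So $\sF$ is generically isomorphic to a sum of sheaves $\sO_Z\otimes\chi$. As $\lambda(\sO_Z\otimes\chi)$ is a root of unity times $\lambda(\sO_Z)$, the first assertion follows.

The generic stalk of $F_*\sO_Z$ has dimension $p^j$ and $A_0$ acts trivially on it. Hence $F_*\sO_Z$ is generically isomorphic to $\sO_Z^{\oplus p^j}$. By \eqref{eq.frob}, we obtain $\lambda(\sO_Z)\equiv p^j\lambda(\sO_Z)\bmod\fa_{j-1}$.
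\end{proof}

Since $1\in\fa_n$, the claim gives $\tau\in\fa_0$. If $Z$ is the orbit of a closed point, then $\lambda(\sO_Z)$ is the number of points of $Z$ fixed by $g$. This number is either $0$ or $|Z|$, and in the second case it is a power of $\ell$. As $\tau\neq0$, the second case occurs, and $\fa_0$ is generated by the smallest such power $\ell^a$. Then $\ell^a$ divides $\tau$, so $a\leq c$.
\end{proof}

\subsection{Main formal theorem}

\begin{terminology}\label{term.formal}
Let $\Gamma$ be a profinite group and $\sI$ a set of closed subgroups that is stable under conjugation. We consider the following properties.
\begin{enumerate}[(a)]
\item \emph{Finite type}: $\sI$ consists of finitely many conjugacy classes, and its members are abelian and generated by $n$ elements, for some $n$.
\item \emph{Fixed point property}: there are integers $c(\ell)\geq0$, equal to zero for all but finitely many primes $\ell$, for which the following holds. Let $N\lhd H$ be open subgroups of $\Gamma$ such that $H/N$ is abelian with cyclic prime-to-$\ell$ part. Then $[H:(H\cap I)N]$ divides $\ell^{c(\ell)}$ for some $I\in\sI$.
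\end{enumerate}
\end{terminology}

\begin{theorem}\label{thm.formal}
If $\sI$ is of finite type and has the fixed point property, then some member of $\sI$ is open in $\Gamma$.
\end{theorem}

\begin{remark}
The hypotheses imply that $\Gamma$ is the union of the members of $\sI$. This alone would not suffice, as shown by the norm-one group of a division algebra over $\Q_\ell$ with its maximal tori. Groups covered by finitely many classes of procyclic subgroups are studied in \cite{BCEL}, also by reduction to prosolvable and $\ell$-adic analytic groups.
\end{remark}

We use the following results of group theory, in which $\Phi$ denotes the Frattini subgroup.
\begin{enumerate}[(G1)]
\item Suppose that all closed subgroups of a pro-$\ell$ group are generated by $r$ elements. Then it has an open powerful subgroup $Q$. The sets $Q_i=\{x^{\ell^i}\mid x\in Q\}$ are open subgroups, with $\Phi(Q_i)=Q_{i+1}$ and $[Q_i,Q_i]\subset Q_{2i+1}$ \cite[1.16, 3.6, 3.10]{DDMS}.
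\item (Tate) Let $P$ be a Sylow $2$-subgroup of a finite group and $N$ a normal subgroup with $N\cap P\subset\Phi(P)$. Then $N$ has a normal $2$-complement \cite[IV, 4.7]{Hup}. Hence $N$ is solvable, by the Feit--Thompson theorem \cite{FT}.
\item (Zassenhaus) The derived length of a solvable subgroup of $\mathrm{GL}_r$ over a field is bounded in terms of $r$ alone \cite[3.7]{Weh}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm.formal}]
Call a prime $\ell$ \emph{good} if $c(\ell)=0$. The hypotheses are preserved when we replace $\Gamma$ by an open normal subgroup and intersect the members of $\sI$ with it. We write $I_1,\ldots,I_s$ for representatives of the conjugacy classes in $\sI$.

\begin{claim}\label{cla.closed}
Let $N\lhd H$ be closed subgroups such that $H/N$ is abelian with procyclic prime-to-$\ell$ part. Then there is $I\in\sI$ with $h^{\ell^{c(\ell)}}\in(H\cap I)N$ for all $h\in H$.
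\end{claim}

\begin{proof}[Proof of claim]
For an open normal subgroup $M\subset\Gamma$, consider the pairs $(j,\gamma)\in\{1,\ldots,s\}\times\Gamma$ such that $\gamma I_j\gamma^{-1}NM$ contains $h^{\ell^{c(\ell)}}$ for all $h\in H$. They form a closed set, which shrinks with $M$. It is nonempty by the fixed point property for $HM/NM$. By compactness, one $I\in\sI$ works for all $M$. As $IN$ is closed, the powers in question lie in $IN\cap H=(H\cap I)N$.
\end{proof}

\begin{claim}\label{cla.sylow}
Set $r=n+\max_\ell c(\ell)$. Every closed pro-$\ell$ subgroup $P\subset\Gamma$ is generated by $r$ elements, and it has an open subgroup contained in a member of $\sI$. If $\ell$ is good, then $P$ itself is contained in a member of $\sI$.
\end{claim}

\begin{proof}[Proof of claim]
Let $M\subset\Gamma$ be open and normal. Apply the fixed point property to $H=PM$ and the preimage $N$ of $\Phi(PM/M)$. It shows that the $\mathbb F_\ell$-vector space $H/N$ has dimension at most $n+c(\ell)$. So every $PM/M$ is generated by $r$ elements, and so is $P$.

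If $\ell$ is good, Claim~\ref{cla.closed} gives $I\in\sI$ with $P=(P\cap I)\Phi(P)$, and thus $P\subset I$. In general, set $c=c(\ell)$ and take $Q\subset P$ as in (G1). The group $Q_c/Q_{2c+1}$ is abelian, and $Q_{2c}$ consists of the $\ell^c$-th powers of elements of $Q_c$. By Claim~\ref{cla.closed}, there is $I\in\sI$ with $Q_{2c}=(Q_{2c}\cap I)\Phi(Q_{2c})$. Hence $Q_{2c}\subset I$.
\end{proof}

Let $P$ be a Sylow pro-$2$ subgroup of $\Gamma$. It is finitely generated, so $\Phi(P)$ is open in $P$. Choose an open normal subgroup $\Gamma_0\subset\Gamma$ with $\Gamma_0\cap P\subset\Phi(P)$. Applying (G2) to the finite quotients of $\Gamma$, we see that $\Gamma_0$ is prosolvable. We replace $\Gamma$ by $\Gamma_0$.

Let $F_\ell$ be the largest closed normal pro-$\ell$ subgroup of $\Gamma$, and set $F=\prod_\ell F_\ell$. Every closed normal pronilpotent subgroup is contained in $F$.

\begin{claim}\label{cla.solvable}
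The group $\Gamma/F$ is solvable.
\end{claim}

\begin{proof}[Proof of claim]
A chief factor of a finite quotient of $\Gamma$ is an $\mathbb F_\ell$-vector space for some $\ell$. It is a quotient of a closed pro-$\ell$ subgroup of $\Gamma$, so its dimension is at most $r$. By (G3), a fixed term of the closed derived series of $\Gamma$ acts trivially on all these chief factors. Its image in each finite quotient is therefore nilpotent. So this term lies in $F$.
\end{proof}

For good $\ell$, set $L_\ell=F_\ell$. For each of the finitely many other primes, use Claim~\ref{cla.sylow} to choose an open subgroup $L_\ell\subset F_\ell$ that is abelian and normal in $\Gamma$. Passing to a subgroup of $\ell$-power multiples, we take it to be torsion-free. Then $L\coloneqq\prod_\ell L_\ell$ is abelian, normal in $\Gamma$, and open in $F$.

\begin{claim}\label{cla.centralizer}
The centralizer of $L$ is open in $\Gamma$.
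\end{claim}

\begin{proof}[Proof of claim]
We first treat a single $L_\ell$. It is a finitely generated $\Z_\ell$-module, so its automorphism group has an open pro-$\ell$ subgroup. Hence a Sylow pro-$\ell$ subgroup $P\supset L_\ell$ of $\Gamma$ has open image in $\Gamma/C_\Gamma(L_\ell)$. If $\ell$ is good, then $P$ is abelian and this image is trivial. Otherwise, $P$ has an open abelian subgroup. That subgroup centralizes a subgroup of finite index in $L_\ell$, and so centralizes the torsion-free group $L_\ell$. In both cases the image of $P$ is finite. Thus $C_\Gamma(L_\ell)$ is open.

For good $\ell$, set $J(\ell)=\{j\mid L_\ell\subset I_j\}$. The function $J$ takes finitely many values. Let $\Sigma$ be a finite set of primes containing all the primes that are not good, together with one good prime for each value of $J$. It suffices to show that an element $g$ centralizing $L_\ell$ for all $\ell\in\Sigma$ centralizes $L_{\ell'}$ for every good $\ell'$.

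Choose a good $\ell\in\Sigma$ with $J(\ell)=J(\ell')$. The closed subgroup generated by $g$ and $L_\ell$ is abelian, with procyclic prime-to-$\ell$ part. By Claim~\ref{cla.closed}, it lies in a conjugate $I$ of some $I_j$. Since $L_\ell$ is normal, we have $j\in J(\ell)=J(\ell')$. Since $L_{\ell'}$ is normal, it follows that $L_{\ell'}\subset I$. As $I$ is abelian and contains $g$, we are done.
\end{proof}

Let $C$ be the subgroup of elements that act trivially on $L$ and on the finite group $F/L$. It is open and normal in $\Gamma$. Suppose that $C\not\subset F$. By Claim~\ref{cla.solvable}, some term $C'$ of the closed derived series of $C$ satisfies $C'\not\subset F$ and $[C',C']\subset F$. Then $[C',[C',C']]\subset L$ and $[C',L]=1$. So $C'$ is nilpotent and normal in $\Gamma$, and hence lies in $F$, a contradiction. Therefore $F$ is open, and so is $L$.

By Claim~\ref{cla.closed} for a good prime, every element of $L$ lies in a member of $\sI$. Only finitely many groups of the form $I\cap L$ occur, because $L$ is abelian, open, and normal. These finitely many closed subgroups cover $L$, so one of them is open.
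\end{proof}

\section{Fundamental groups: Characteristic zero}

\subsection{Main theorem}
We prove one statement covering both the local and the global case.

\begin{theorem}\label{thm.acyclic}
Let $S$ be as in \S\ref{sec.acyclic}. Let $Y$ be a regular integral projective $S$-scheme, $B$ an SNC divisor on $Y$, and $\Gamma$ a quotient of $\pi_1(Y\smallsetminus B)$. Suppose that $Y_M$ is acyclic for arbitrarily small open normal subgroups $M\subset\Gamma$. Then some inertia group is open in $\Gamma$.
\end{theorem}

\begin{proof}
The set $\sI$ of inertia groups is of finite type by Lemma~\ref{lem.inertia}. By Theorem~\ref{thm.formal}, it suffices to verify the fixed point property with $c(\ell)=c(\dim Y,\ell)$.

Let $N\lhd H$ be as in Terminology~\ref{term.formal}. Choose an open normal subgroup $M$ of $\Gamma$ such that $M\subset N$ and $Y_M$ is acyclic. Let $W\to Y_M$ be a $\Gamma/M$-equivariant good resolution, with reduced closed fiber $E$. The group $A=H/N$ acts on the projective $k$-scheme $E'=E/(N/M)$, and $H^i(E',\sO_{E'})=H^i(E,\sO_E)^{N/M}$. By Lemma~\ref{lem.fiber} and Proposition~\ref{prop.fixed}, some closed point of $E'$ has a stabilizer $A'\subset A$ of index dividing $\ell^{c(\ell)}$.

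Let $w\in E(k)$ lie over that point. Then $A'$ is the image of the stabilizer of $w$ in $H/M$. This stabilizer fixes the image of $w$ in $Y_M$, so it is contained in $IM/M$ for some $I\in\sI$. As $H\cap IM=(H\cap I)M$, we conclude that $A'\subset(H\cap I)N/N$.
\end{proof}

\begin{theorem}\label{thm.local}
Work in Setup~\ref{setup.main} with $\Q\subset R$. A rational tower $\Gamma$ has an open normal abelian subgroup generated by $d$ elements. If $\Gamma$ is also quasi-\'etale, then it is finite.
\end{theorem}

\begin{proof}
Choose a projective resolution $Y\to X$ and an SNC divisor $B$ such that $Y\smallsetminus B$ maps isomorphically onto an open subset of $U$. Then $\Gamma$ is a quotient of $\pi_1(Y\smallsetminus B)$. Each $Y_N$ is projective and birational over $X_N$, so it is acyclic over $S=X$. By Theorem~\ref{thm.acyclic}, some inertia group contains an open normal subgroup $N$ of $\Gamma$. By Lemma~\ref{lem.inertia}, $N$ is abelian and generated by $d$ elements.

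If $\Gamma$ is quasi-\'etale, we may take $U=X_\reg$ by purity of the branch locus. Then $U_N$ is big in $X_N$. The group $N$ is a quotient of $\pi_1(U_N)^{\mathrm{ab}}$, which is finite by Lemma~\ref{lem.abelian}.
\end{proof}

\begin{corollary}\label{cor.kummer}
Suppose that the tower $\Gamma=\pi_1(U)$ is rational. Then there are an open normal subgroup $N$ and units $f_1,\ldots,f_r$ on $U_N$, with $r\leq d$, whose Kummer characters give an isomorphism $\pi_1(U_N)\cong\hat\Z(1)^r$.
\end{corollary}

\begin{proof}
Take $N=\pi_1(U_N)$ as in Theorem~\ref{thm.local}. By Lemma~\ref{lem.abelian}, it is the product of a finite group and a power of $\hat\Z$. Replacing $N$ by its subgroup of $e$-th powers, for a suitable $e$, we may assume that it is torsion-free. For this $N$, the finite kernel in Lemma~\ref{lem.abelian} is trivial. We have $r\leq d$ because $N$ is generated by $d$ elements.
\end{proof}

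\begin{corollary}\label{cor.forms}
Let $U$ be a smooth quasi-projective complex variety such that $\pi_1(U)$ is not virtually abelian. Then some connected Galois \'etale cover of $U$ has a smooth projective model $W$ with $H^0(W,\Omega^i_W)\neq0$ for some $i>0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm.acyclic} to an SNC compactification of $U$ over $S=\Spec\C$, and use Hodge symmetry.
\end{proof}

\subsection{Some examples of towers}\label{sec.examples}
Here $X$ is the henselization of a complex variety at a closed point.

\begin{example}[Log canonical boundaries]
Suppose that $(X,\Delta_0)$ is KLT, that $(X,\Delta)$ is log canonical, and that $D\leq\lfloor\Delta\rfloor$. Consider a cover of degree $n\geq2$ that is \'etale over $U=X_\reg\smallsetminus D$. The pair $\bigl(X,(1-\frac1n)\Delta+\frac1n\Delta_0\bigr)$ is KLT, and its crepant pullback to the cover has effective boundary. So the cover has rational singularities \cite[5.20, 5.22]{KM}, and Theorem~D applies. This includes the purely log terminal pairs of \cite{CS}, and $D$ may have any number of components. In this example, virtual abelianity can also be deduced from \cite{BFMS}, which uses the boundedness of Fano varieties.
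\end{example}

\begin{example}[Beyond KLT type]
Take the cone over a Barlow surface, with respect to a sufficiently ample line bundle that is primitive in the Picard group. The surface is simply connected with $p_g=q=0$. So the vertex is a rational singularity without nontrivial quasi-\'etale covers, and it satisfies the hypothesis of Theorem~A. It is not of KLT type, because the surface is of general type.
\end{example}

\begin{example}[The covers must be rational]
Take a surface singularity whose resolution graph consists of a rational $(-3)$-curve meeting three disjoint rational curves of self-intersections $-2$, $-3$, and $-7$. It is rational, but the fundamental group of its link surjects onto the $(2,3,7)$ triangle group. Similarly, the complement of the cusp $x^2+y^3=0$ in the regular plane germ has the profinite braid group on three strands as its fundamental group. Here an irrational cover is $z^6=x^2+y^3$.
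\end{example}

\section{Fundamental groups: Positive and mixed characteristic}

We now transfer the results of the previous section to splinters. In \cite{BGO} and \cite{CS}, finiteness passes from characteristic $p$ to characteristic zero. We use the same root stacks to go in the opposite direction.

\subsection{Splinters with a liftable resolution}
Let $k$ be an algebraically closed field of characteristic $p>0$, with ring of Witt vectors $V$. Let $X=\Spec R$ be the henselization of a normal $k$-variety of dimension $d\geq2$ at a closed point, and let $D$ be a reduced divisor on $X$.

\begin{definition}\label{def.liftable}
The pair $(X,D)$ is \emph{liftable} if there are a flat $V$-scheme $\sX$ of finite type, a section $\sigma\colon\Spec V\to\sX$, a projective morphism $f\colon\sY\to\sX$ with $\sY$ smooth over $V$, and a relative SNC divisor $\sB\subset\sY$, such that:
\begin{enumerate}[(a)]
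\item $X$ is the henselization of $\sX_k$ at the closed point $x$ of $\sigma$;
\item $f$ restricts to an open immersion on $\sY\smallsetminus\sB$, and the preimage of this open subset in $X$ is a dense subset of $X_\reg\smallsetminus D$;
\item the set $f^{-1}(\sigma)$ is a union $\sE$ of components of $\sB$.
\end{enumerate}
\end{definition}

If $(X,D)$ is liftable, then so is $(X,0)$.

\begin{theorem}\label{thm.liftable}
Suppose that $R$ is a splinter and that $(X,D)$ is $F$-pure and liftable. Then $\Gamma=\pi_1^{\mathrm t,D}(X_\reg)$ has order prime to $p$, and it has an open normal abelian subgroup generated by $d$ elements. If $D=0$, then $\Gamma$ is finite.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem.splinter}, the order of $\Gamma$ is prime to $p$ and every $R_N$ is a splinter. Let $\sR$ be the henselization of $\sX$ at $x$. Since $\sR/p\sR=R$ is normal, $\sR$ is a normal domain of dimension $d+1$. The section $\sigma$ factors through $\Spec\sR$. We base change $\sY$ and $\sB$ to $\sR$, without changing the notation. Write $\sU=\sY\smallsetminus\sB$, and let $Y$ and $U$ be the reductions of $\sY$ and $\sU$ modulo $p$. Then $Y\to X$ and $\sY\to\Spec\sR$ are projective resolutions, and $\Gamma$ is a quotient of $\pi_1(U)$.

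\begin{claim}
The map $\pi_1(U)\to\pi_1(\sU)$ is an isomorphism on maximal prime-to-$p$ quotients.
\end{claim}

\begin{proof}[Proof of claim]
Let $G$ be a finite group of order $e$ prime to $p$. Let $\sY^{(e)}$ be the stack obtained by extracting an $e$-th root of each component of $\sB$, and let $Y^{(e)}$ be its reduction modulo $p$. By \eqref{eq.local}, $G$-torsors over $\sU$ and $U$ are the same as $G$-torsors over $\sY^{(e)}$ and $Y^{(e)}$, respectively. Both stacks are proper over the henselian ring $\sR$, and they have the same closed fiber. By proper base change, restriction to that fiber is an equivalence on finite \'etale covers; cf.\ \cite[Lemma 2.2]{BGO}. (The case of these stacks follows from that of schemes, by descent along a finite cover by a scheme.)
\end{proof}

Thus $\Gamma$ is a tower over $\sU$. Fix an open normal subgroup $N$. Let $\sY_N$ be the corresponding cover of $\sY$ and set $\sR_N=H^0(\sY_N,\sO)$. This ring is the normalization of $\sR$ in the cover, so it is a local normal domain. Taking invariants under $\mu_e^r$ commutes with reduction modulo $p$. Hence \eqref{eq.local} shows that $\sY_N$ reduces to the normal scheme $Y_N$ modulo $p$. It also shows that the reduced preimage $\sE_N$ of $\sE$ is flat over $V$, with reduced special fiber.

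\begin{claim}\label{cla.flat}
We have $\sR_N/p\sR_N=R_N$.
\end{claim}

\begin{proof}[Proof of claim]
We use a depth argument as in \cite{Kol}. Set $T=H^1(\sY_N,\sO)$. Multiplication by $p$ on $\sO_{\sY_N}$ yields an exact sequence
\[
0\to\sR_N/p\sR_N\to R_N\to Q\to0,
\]
together with inclusions $Q\subset T$ and $T/pT\subset H^1(Y_N,\sO)$. Suppose that $Q\neq0$, and let $\q\subset R$ be a minimal prime of its support. By (S1), $R_N$ has rational singularities in codimension $2$. So $H^1(Y_N,\sO)$ vanishes at all primes of $R$ of height at most $2$ \cite[Proposition 1.2]{Lip}. By Nakayama's lemma, $T$ vanishes there too. Therefore $\q$ has height at least $3$ in $R$.

Localize at $\q$ and write $M=(\sR_N)_\q$. Since $R_N$ is Cohen--Macaulay and $Q_\q$ has finite length, the sequence gives
\[
H^1_\q(M/pM)\cong Q_\q\qquad\text{and}\qquad H^2_\q(M/pM)=0.
\]
The second equality shows that multiplication by $p$ is surjective on $H^2_\q(M)$. Now $M$ is a reflexive module over the normal domain $\sR_\q$, whose dimension is at least $4$. Hence $\operatorname{depth}M_{\mathfrak p}+\dim\sR_\q/\mathfrak p\geq3$ for every non-maximal prime $\mathfrak p$. By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, $H^2_\q(M)$ is finitely generated, and so it is zero. As $H^1_\q(M)=0$ as well, we get $H^1_\q(M/pM)=0$. This contradicts $Q_\q\neq0$.
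\end{proof}

Let $\bar\eta$ be a geometric point over the generic point of $\sigma$.

\begin{claim}\label{cla.onepoint}
There is exactly one point of $\Spec\sR_N$ over $\bar\eta$.
\end{claim}

\begin{proof}[Proof of claim]
As a set, the special fiber of $\sE_N$ is the fiber of $\sY_N$ over the closed point of $\Spec\sR_N$. It is therefore connected. It is also reduced, so its ring of global functions is $k$. Since $\sE_N$ is proper and flat over $V$, its geometric generic fiber is connected, by semicontinuity. That fiber surjects onto the finite set of points over $\bar\eta$.
\end{proof}

Let $\tilde R$ be the strict henselization of $\sR$ at $\bar\eta$. It is an excellent strictly local normal $\Q$-algebra of dimension $d$. By Claim~\ref{cla.onepoint}, $\tilde R\otimes_\sR\sR_N$ is a strict henselization of $\sR_N$, and in particular a normal domain. Hence $\Gamma$ is a tower over the preimage of $\sU$ in $\Spec\tilde R$, and its members are the spectra of the rings $\tilde R\otimes_\sR\sR_N$. By Claim~\ref{cla.flat}, (S1), and (S2), each $\sR_N$ is pseudo-rational. So this tower is rational, and Theorem~\ref{thm.local} provides the required open subgroup.

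Suppose that $D=0$. By Claim~\ref{cla.flat} and the fiberwise criterion for flatness, $\sR\to\sR_N$ is \'etale over every point of $X_\reg\subset\Spec\sR$. So the branch locus meets $\{p=0\}$ in dimension at most $d-2$, and it has dimension at most $d-1$. The tower over $\tilde R$ is therefore quasi-\'etale, and $\Gamma$ is finite by Theorem~\ref{thm.local}.
\end{proof}

\subsection{Liftability via spreading out}
The next proposition completes the proof of Theorem~B.

\begin{proposition}\label{prop.largep}
For every $\nu$ there is $p_0(\nu)$ such that the following holds for $p>p_0(\nu)$. If a normal subvariety of $\mathbb A^\nu_k$ of dimension at least $2$ and a reduced divisor on it are defined by equations of degree at most $\nu$, then the henselization of this pair at any closed point is liftable.
\end{proposition}

\begin{proof}
Move the point to the origin. The pairs in question, in all characteristics, are then among the geometric fibers of a single family $\sD\subset\sX\subset\mathbb A^\nu_T$. Here $T$ is of finite type over $\Z$ and $\sX$ contains the zero section $\sigma$. By noetherian induction, we may assume that $T$ is integral, and it suffices to find $p_0$ for a nonempty open subset of $T$. This is clear if $T$ does not dominate $\Spec\Z$, or if the fibers in question are not dense in $T$.

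In the remaining case, by constructibility, the generic fiber of $\sX$ is a geometrically integral variety of characteristic zero in which $\sD\cup\sigma$ is nowhere dense. Choose a projective log resolution of it that is an isomorphism over a dense open subset avoiding $\sD\cup\sigma$. We require the complement of this subset to be an SNC divisor and the preimage of $\sigma$ to be a divisor. After shrinking $T$, these data spread out to $\sY\to\sX$ and $\sB$. We may assume that $\sX$ is flat over $T$, that $\sY$ is smooth over $T$, and that $\sB$ is a relative SNC divisor. We may further assume that the preimage of $\sigma$ is a union of components of $\sB$, and that $\sY\smallsetminus\sB$ is an open subset of $\sX\smallsetminus\sD$ meeting every fiber. Finally, we may assume that $T$ is affine and smooth over $\Z$. Then every $k$-point of $T$ lifts to a $V$-point, and pulling back along it gives the data of Definition~\ref{def.liftable}.
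\end{proof}

\begin{question}\label{que.allp}
Does Theorem~\ref{thm.liftable} hold without liftability? We use the lifting to gain access to resolutions and to Lemma~\ref{lem.fiber}, whose proof is Hodge-theoretic. Theorem~\ref{thm.formal} is independent of the characteristic.
\end{question}

\subsection{Projective splinters of mixed characteristic}

\begin{theorem}\label{thm.mixed}
Let $V$ be a complete discrete valuation ring of mixed characteristic with algebraically closed residue field. Let $\sX$ be an integral, flat, projective $V$-scheme that is a splinter. Then $\Gamma=\pi_1(\sX_\reg)$ is finite.
\end{theorem}

\begin{proof}
Splinters are normal, so we may replace $V$ by $H^0(\sX,\sO_\sX)$. Let $K$ be its fraction field. Then $\sX_{\bar K}$ is a normal projective variety.

We first check that every connected quasi-\'etale cover $\sX'\to\sX$ is a splinter; cf.\ \cite{KV}. Let $\sX''\to\sX'$ be finite and surjective, and choose a splitting $\psi\colon\sO_{\sX''}\to\sO_\sX$, where we omit pushforwards. The trace pairing makes $\sO_{\sX'}$ self-dual over $\sO_\sX$. So $\psi=\Tr\circ\theta$ for an $\sO_{\sX'}$-linear map $\theta\colon\sO_{\sX''}\to\sO_{\sX'}$. The element $\theta(1)$ lies in the discrete valuation ring $H^0(\sX',\sO_{\sX'})$ and has trace $1$. Its trace is a sum of its conjugates over $K$, all of which have the same valuation. So $\theta(1)$ is a unit, as required. By (S3), the components of $\sX'_{\bar K}$ are therefore acyclic over $\bar K$.

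Let $\Gamma_0\subset\Gamma$ be the image of $\pi_1\bigl((\sX_{\bar K})_\reg\bigr)$. For an open normal subgroup $N\subset\Gamma$, the cover of $\sX_{\bar K}$ corresponding to $N\cap\Gamma_0$ is a component of $(\sX_N)_{\bar K}$, and so it is acyclic. Apply Theorem~\ref{thm.acyclic} to a log resolution of $\sX_{\bar K}$. It shows that $N\cap\Gamma_0$ is abelian for some $N$. This group is finite by Lemma~\ref{lem.abelian}, and hence so is $\Gamma_0$.

The group $\pi_1\bigl((\sX_K)_\reg\bigr)$ surjects onto $\Gamma$. So $\Gamma_0$ is normal and $\Gamma/\Gamma_0$ is a quotient of $\operatorname{Gal}(\bar K/K)$. A finite quotient of $\Gamma/\Gamma_0$ corresponds to an extension $K'/K$ such that the normalization of $\sX$ in $K(\sX)\otimes_KK'$ is quasi-\'etale over $\sX$. Fix a component of the special fiber of $\sX$, of multiplicity $\mu$. A uniformizer of $V$ still vanishes to order $\mu$ along any prime divisor over that component. Since $K'/K$ is totally ramified, $[K':K]$ divides $\mu$. Thus $\Gamma/\Gamma_0$ is finite.
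\end{proof}

\end{document}
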